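# Smoothly h-cobordant 4-manifolds need not be s-cobordant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many closed orientable smooth 4-manifolds that are smoothly h-cobordant and pairwise not simple homotopy equivalent. We also construct infinitely many that are smoothly h-cobordant and simple homotopy equivalent, but pairwise not s-cobordant, even topologically. The main tool is a stabilisation, different from the usual one by $S^2\times S^2$, after which a Whitehead torsion can be realised by a smooth h-cobordism without becoming inertial.

## 1. Introduction

Are smoothly h-cobordant 4-manifolds always smoothly s-cobordant? This question was raised by Kasprowski, Powell and Ray [KPR, Question 1.16]. It is part of Problem 4.18 of the K3 list [K3], and Kupers and Powell record it as open [KP, Question 1.2]. We answer it negatively in two ways.

**Theorem A.** There is an infinite family of closed connected orientable smooth 4-manifolds that are pairwise smoothly h-cobordant and pairwise not simple homotopy equivalent.

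**Theorem B.** There is an infinite family of closed connected orientable smooth 4-manifolds that are pairwise smoothly h-cobordant and pairwise simple homotopy equivalent, but of which no two are topologically s-cobordant.

The non-existence statements allow arbitrary orientations and identifications of fundamental groups. The fundamental groups are $(F_r\times C_9)*\mathbb Z^4*\cdots*\mathbb Z^4$, where $F_r$ is free of rank $r=1$ in Theorem A and $r=2$ in Theorem B. Within either family the manifolds are pairwise non-homeomorphic. Their products with $S^1$ are all diffeomorphic, by the product formula for torsion and the six-dimensional s-cobordism theorem.

### Previous results

- Kasprowski, Powell and Ray [KPR, Theorem 1.10] found arbitrarily large *finite* families of *topological* 4-manifolds that are h-cobordant and simple homotopy equivalent but not s-cobordant.
- Nagy, Nicholson and Powell [NNP] found infinite families of h-cobordant *topological* 4-manifolds that are pairwise not simple homotopy equivalent. Both this construction and the preceding one rely on Freedman's work, and neither provides smooth structures.
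- Pairs of *smooth* 4-manifolds that are homotopy equivalent but not simple homotopy equivalent exist by Kasprowski–Nicholson–Veselá [KNV] together with Hambleton–Ünlü [HU]. Kasprowski and Nicholson [KN] obtained such pairs with finite fundamental group. These pairs remain distinct after stabilisation by $S^2\times S^2$, so they are *not h-cobordant*.
- Kupers and Powell [KP] answered the question *positively* for oriented 4-manifolds with finite cyclic fundamental group, and in some other cases with finite fundamental group. They also showed that the standard construction of an h-cobordism with prescribed torsion can fail over a 4-manifold.

Theorem A answers the smoothly h-cobordant version of [KPR, Question 1.14]. Theorem B answers both parts of [KPR, Question 1.11], which asks whether smooth examples of this kind exist and how large a family of them can be. Since the family is infinite, it improves on [KPR, Theorem 1.10] in the topological category too.

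### Method

Jahren and Kwasik [JK] study *inertial* h-cobordisms, those whose two ends are homeomorphic. If the ends of an h-cobordism on $Y$ with torsion $\sigma$ are s-cobordant, then $\sigma$ is also the torsion of an inertial h-cobordism. We use three facts, all of which appear in [JK].

1. Inertial torsions are constrained by duality: $\bar\sigma-\sigma$ must be the torsion of a self-equivalence of $Y$.
2. Nested neighbourhoods of 2-complexes produce h-cobordisms already in dimension five. This is construction A of [JK], which follows Hausmann.
3. Homotopy self-equivalences act on the Whitehead group and need not preserve the inertial torsions. This is the mechanism behind Theorem B.

To use these we need 4-manifolds on which (2) realises many torsions while (1) remains a real restriction. Let $Z$ be the 2-skeleton of the torus $T^4$, that is, the complex of the presentation
$$\mathbb Z^4=\langle a,b,c,d\mid [a,b],[c,d],[a,c],[a,d],[b,c],[b,d]\rangle .$$
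Fix an orientable smooth 5-dimensional handlebody $N$ modelled on this presentation, and put $D=\partial N$. Write $Z_k$, $N_k$ and $D_k=\partial N_k$ for the $k$-fold wedge, boundary sum and connected sum.

**Theorem C.** Let $H$ be a group and $\sigma\in\operatorname{Wh}(H)$. There is an integer $k\ge1$, depending only on $H$ and $\sigma$, with the following property. For every closed connected oriented smooth 4-manifold $M$ and every homomorphism $\theta\colon H\to\pi_1M$, there is a smooth h-cobordism on $M\#D_k$ with torsion $\theta_*\sigma$.

The proof adapts Metzler's device for absorbing commutators into free factors [Me]. He used $C_2\times C_4$ where we use $\mathbb Z^4$. The uniformity of $k$ gives infinite families. The equality $H_2(Z)=H_2(\mathbb Z^4)$ lets us control self-equivalences of $M\#D_k$, in the spirit of the arguments of Metzler and Lustig [Lu] for 2-complexes.

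We do not settle the other part of Problem 4.18, which asks for realisation with no stabilisation at all.

## 2. Preliminaries on torsion

We use the sum and product formulas for Whitehead torsion, and the composition formula $\tau(ff')=\tau(f)+f_*\tau(f')$; see [Co].

An h-cobordism $(W;Y,Y')$ has a *natural equivalence* $h\colon Y'\to W\to Y$. If $Y$ is a closed oriented 4-manifold and $\sigma=\tau(W,Y)$, then by [Mi1, §10] and [JK, §§2, 6],
$$h_*\tau(W,Y')=\bar\sigma,\qquad \tau(h)=\bar\sigma-\sigma. \tag{1}$$
The bar denotes conjugate transposition. Compact topological manifolds have canonical simple homotopy types, which agree with the usual ones for smooth manifolds [KS, Essay III]. The natural equivalence of a topological s-cobordism is therefore simple.

We also need the torsion of a self-equivalence of a chain complex (compare [Ge]). Call a bounded complex $\mathcal E$ of modules over a ring $S$ *finite* if there is a quasi-isomorphism $\mathcal P\to\mathcal E$ from a bounded complex of finitely generated free modules. In particular, a module is finite in this sense if it has a finite free resolution. An extension of finite complexes is finite.

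A quasi-isomorphism $f\colon\mathcal E\to\mathcal E$ lifts, uniquely up to homotopy, to a self-equivalence of $\mathcal P$. Let $\tau(f)\in K_1(S)/\langle[-1]\rangle$ be the torsion of the lift, computed with the same basis in source and target. By the composition formula it is independent of the choices.

**Lemma 2.1.** Let $0\to\mathcal E'\to\mathcal E\to\mathcal E''\to0$ be an exact sequence of finite complexes, and let $(f',f,f'')$ be an endomorphism of this sequence consisting of quasi-isomorphisms. Then $\tau(f)=\tau(f')+\tau(f'')$. Consequently, if every $H_j(\mathcal E)$ has a finite free resolution, then
$$\tau(f)=\sum_j(-1)^j\tau(H_j(f)).$$

*Proof.* Using a mapping cylinder, choose $\mathcal P\to\mathcal E$ so that it restricts to a quasi-isomorphism $\mathcal P'\to\mathcal E'$ on a subcomplex spanned by part of a basis. Then $\mathcal P/\mathcal P'\to\mathcal E''$ is a quasi-isomorphism.

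Lift $f'$ up to homotopy to $\mathcal P'$. The lift and the homotopy extend over $\mathcal P$, because $\mathcal P/\mathcal P'$ is bounded and free and $\mathcal P\to\mathcal E$ is a quasi-isomorphism. The resulting lift of $f$ is block triangular, and its diagonal blocks lift $f'$ and $f''$. This proves additivity. For the last assertion, apply additivity to the filtration of $\mathcal E$ by canonical truncations. ∎

## 3. Proof of Theorem C

**Lemma 3.1.** Given $\sigma\in\operatorname{Wh}(H)$, there is $k\geq 1$ with the following property. For every finite connected complex $M$ and every $\theta\colon H\to\pi_1M$, there are a complex $X'$, obtained from $M$ by attaching finitely many 1-cells and 2-cells, and a homotopy equivalence
$$\xi\colon X'\to X=M\vee Z_k$$
that is the identity on $M$ and has torsion $\theta_*\sigma$.

*Proof.* Represent $\sigma$ by $R\in GL_m(\mathbb ZH)$. Let $K$ be the kernel of the retraction $H*F(z_1,\dots,z_m)\to H$ that kills the $z_i$. It is free on the $H$-conjugates of the $z_i$, so $K/[K,K]$ is the free $\mathbb ZH$-module on the $z_i$. Choose $\rho_i\in K$ representing $\sum_jR_{ij}z_j$.

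Since $R$ is invertible, the normal closure of the $\rho_i$ maps onto $K/[K,K]$. Hence there are finitely many elements $u_l,v_l\in K$, for $1\le l\le k$, such that
$$z_1,\dots,z_m\in\langle\!\langle\,\rho_1,\dots,\rho_m,\ [u_1,v_1],\dots,[u_k,v_k]\,\rangle\!\rangle. \tag{2}$$
This fixes $k$. Now apply $\theta*\mathrm{id}$ to all these words, keeping their names. Then (2) holds in $\pi_1M*F(z_1,\dots,z_m)$.

Form $X'$ from $M$ by attaching loops $z_i,a_l,b_l,c_l,d_l$, and then 2-cells along the words
$$\rho_i,\qquad [a_l,b_l]u_l^{-1},\qquad [c_l,d_l]v_l^{-1},\qquad [a_l,c_l],\ [a_l,d_l],\ [b_l,c_l],\ [b_l,d_l].$$
The last four relations imply that $[a_l,b_l]$ commutes with $[c_l,d_l]$. So $[u_l,v_l]=1$ in $\pi_1X'$. By (2) all the $z_i$ are trivial, and hence so are all the $u_l$ and $v_l$. Therefore $\pi_1X'=\pi_1M*(\mathbb Z^4)^{*k}=:\pi$.

Define $\xi$ to be the identity on $M$ and on the loops $a_l,b_l,c_l,d_l$, and to collapse the loops $z_i$. The words $\rho_i,u_l,v_l$ become null-homotopic loops in $M$. Using null-homotopies in $M$, extend $\xi$ so that the cells $\rho_i$ map into $M$, and each remaining 2-cell maps to the corresponding cell of $Z_k$ modulo $M$.

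The map $\xi$ is an isomorphism on $\pi_1$. The chain map
$$C_*(X',M;\mathbb Z\pi)\to C_*(X,M;\mathbb Z\pi)$$
kills the basis elements $z_i,\rho_i$ and takes the others bijectively to a cellular basis. Its kernel is the based complex $\mathbb Z\pi^m\to\mathbb Z\pi^m$, in degrees 2 and 1, with matrix $\theta(R)$. Thus $\xi$ is a homotopy equivalence with torsion $\pm\theta_*\sigma$. The sign depends only on conventions, and if it is negative we start with $R^{-1}$ instead. ∎

*Proof of Theorem C.* Apply Lemma 3.1 to $\bar\sigma$. Put
$$V=(M\times[0,1])\,\natural\,N_k,$$
with the sum taken along $M\times1$. This is a cobordism from $M$ to $Y=M\#D_k$ with handles of index 1 and 2. It is simple homotopy equivalent to $X$ relative to $M$, so we regard $\xi$ as a map $X'\to V$.

Represent the images of the 1-cells of $X'\setminus M$ by disjoint embedded arcs with ends on $M$. Thicken these arcs, together with a collar of $M$, to a submanifold $V''\subset V$ disjoint from $Y$. The upper boundary $\partial_+V''$ has the same fundamental group as $V''$. We may therefore represent the attaching maps of the 2-cells by disjoint embedded circles in $\partial_+V''$.

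The map $\xi$ supplies singular discs in $V$ bounded by these circles. Since $2+1<5$, we can push the discs off the arcs, and then out of the interior of $V''$, relative to their boundaries. Since $2+2<5$, we can make them disjoint and neatly embedded. Add their tubular neighbourhoods to $V''$.

The result is a smooth submanifold $V'\subset V$, disjoint from $Y$, which is a cobordism from $M$ to a 4-manifold $Y'$ with handles of index 1 and 2. By construction $\xi$ is homotopic to a simple equivalence $X'\to V'$ followed by the inclusion $V'\subset V$.

Let $W$ be the closure of $V\setminus V'$. Turned upside down, $V$ and $V'$ have only handles of index 3 and 4. So the inclusions $Y\to V$, $Y'\to V'$ and $W\to V$ are isomorphisms on $\pi_1$. The same then holds for $Y\to W$ and $Y'\to W$.

By excision, $C_*(W,Y';\mathbb Z\pi)=C_*(V,V';\mathbb Z\pi)$, which is acyclic with torsion $\theta_*\bar\sigma$. By Poincaré–Lefschetz duality, $C_*(W,Y;\mathbb Z\pi)$ is also acyclic. Hence $W$ is a smooth h-cobordism, and (1) gives $\tau(W,Y)=\theta_*\sigma$. ∎

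## 4. The torsions

From now on $C=\langle g\rangle$ is cyclic of order 9, and
$$\Lambda=\mathbb ZC/(1+g+\dots+g^8).$$
This ring is reduced and is free as an abelian group. The element $g-1$ is not a zero divisor in $\Lambda$, and $\Lambda/(g-1)=\mathbb Z/9$.

Let $NK_1(\Lambda)$ be the kernel of the map $K_1(\Lambda[t])\to K_1(\Lambda)$ given by $t\mapsto0$. The Bass–Heller–Swan decomposition [Ba, XII, §7] provides a projection
$$\nu\colon K_1(\Lambda[t^{\pm1}])\to NK_1(\Lambda).$$
It is the identity on $NK_1(\Lambda)$, and it kills both $[t]$ and the image of $K_1(\Lambda[t^{-1}])$. In particular it kills $K_1(\Lambda)$, and it induces a homomorphism $\nu$ on $\operatorname{Wh}(\langle t\rangle\times C)$. For $n\ge1$, write $\phi_n$ for the maps induced by $t\mapsto t^n$, $g\mapsto g$.

The non-vanishing of $NK_1(\mathbb ZC)$ is due to Martin [Ma], and the use of $\phi_n$ to obtain infinitely many elements goes back to Farrell [Fa]. We need a version that is detected over $\Lambda$.

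**Lemma 4.1.** There is $\sigma\in\operatorname{Wh}(\langle t\rangle\times C)$ such that the elements $\nu\phi_n(\bar\sigma-\sigma)$, for $n\ge1$ prime to 3, are pairwise distinct.

*Proof.* We have $\Lambda=\mathbb Z[g]/(\Phi_3\Phi_9)$, where $\Phi_j$ is the cyclotomic polynomial, and $\Phi_9\equiv3 \pmod{\Phi_3}$. So $\Lambda$ is the pullback of the surjections
$$\mathbb Z[\zeta_3]\longrightarrow\mathbb F_3[\varepsilon]\longleftarrow\mathbb Z[\zeta_9],\qquad \varepsilon=g-1,\quad\varepsilon^2=0.$$
By [Mi2, Theorem 6.4] there is a natural exact sequence
$$K_2(\mathbb Z[\zeta_3][t])\oplus K_2(\mathbb Z[\zeta_9][t])\to K_2(\mathbb F_3[\varepsilon][t])\xrightarrow{\ \partial\ }K_1(\Lambda[t]).$$
The two cyclotomic rings are regular. By homotopy invariance [Qu], $\ker\partial$ therefore lies in the constant subgroup $K_2(\mathbb F_3[\varepsilon])$.

Van der Kallen [vdK] gives a natural isomorphism $K_2(A[\varepsilon])\cong K_2(A)\oplus\Omega^1_{A/\mathbb Z}$ for commutative rings $A$ containing $1/2$. For $A=\mathbb F_3[t]$, the summand $\Omega^1_{A/\mathbb Z}=\mathbb F_3[t]\,dt$ is killed by $t\mapsto0$. It thus meets the constant subgroup trivially, and $\partial$ embeds it in $NK_1(\Lambda)$. Put $\eta=\partial(dt)$. The elements
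$$\phi_n\eta=\partial(nt^{n-1}dt),\qquad 3\nmid n,$$
are pairwise distinct.

Since $\Lambda$ is reduced, the units of $\Lambda[t]$ are constant, and so $\det\eta=1$. Also $SK_1((\mathbb Z/9)[t])=SK_1(\mathbb F_3[t])=0$. Hence $\eta$ maps to zero in $K_1((\mathbb Z/9)[t])$. The ring $\mathbb ZC$ is the pullback of $\Lambda\to\mathbb Z/9\leftarrow\mathbb Z$, so the Mayer–Vietoris sequence lifts $\eta$ to $K_1(\mathbb ZC[t])$.

Let $\sigma$ be the image of a lift in the Whitehead group. Then $\nu\phi_n\sigma=\phi_n\eta$. On the other hand $\phi_n\bar\sigma$ comes from $K_1(\mathbb ZC[t^{-1}])$, so $\nu\phi_n\bar\sigma=0$. ∎

Fix this $\sigma$, and fix the integer $k$ that Theorem C assigns to it.

## 5. The manifolds

Let $\zeta=e^{2\pi i/9}$. Let $L$ and $L'$ be the quotients of $S^3\subset\mathbb C^2$ by the actions of $C$ in which $g$ acts as $\operatorname{diag}(\zeta,\zeta)$ and $\operatorname{diag}(\zeta^2,\zeta^5)$, respectively. The Hopf map makes $L$ a principal circle bundle over $S^2$, with Euler number $\pm9$ and with fibre representing $g$. Let $U\subset L$ be the preimage of a closed disc.

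The next lemma is a standard construction of degree-one maps; compare [HWZ].

**Lemma 5.1.** There is a degree-one homotopy equivalence $e_0\colon L'\to L$ that preserves $g$ and restricts to a diffeomorphism $e_0^{-1}(U)\to U$.

*Proof.* Let $U'$ be a tubular neighbourhood of a knot in $L'$ representing $g$. Let $E$ and $E'$ be the exteriors of $U$ and $U'$. Note that $E$ is a solid torus. We have
$$H^2(E')\cong H_1(E',\partial E')\cong H_1(L',U')=0,$$
and $E'$ has Euler characteristic zero. So $H_1(E')\cong\mathbb Z$, and $H_1(\partial E')\to H_1(E')$ is onto. In terms of a longitude $\lambda$ and the meridian $\mu$, the kernel is generated by $9\lambda-q\mu$, where $q/9\in\mathbb Q/\mathbb Z$ is the self-linking number of $g$. The same holds for $E$.

The self-linking numbers of $g$ in $L$ and $L'$ agree, because $2\cdot5\equiv1\cdot1\pmod 9$. We can therefore choose longitudes with the same integer $q$. Take a diffeomorphism $U'\to U$ matching meridians and longitudes. The induced homomorphism $\pi_1\partial E'\to\pi_1E=\mathbb Z$ extends over $\pi_1E'$. As $E\simeq S^1$, the boundary map extends to $E'\to E$, and we may take it to send interior to interior.

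The resulting map $L'\to L$ has degree one and preserves $g$. It lifts to a degree-one map of $S^3$, so it is a homotopy equivalence. ∎

Let $P_1=S^1\times L$, a principal circle bundle over $B_1=S^1\times S^2$. Let $O\subset S^1\times\operatorname{int}U$ be the preimage of a small 3-ball in $B_1$, and put
$$Q=P_1\setminus\operatorname{int}O,\qquad Q'=(\mathrm{id}\times e_0)^{-1}(Q)\subset S^1\times L'.$$
The fibre sum $P_2=Q\cup_\partial Q$ is a principal circle bundle over the oriented connected sum $B_2=B_1\#B_1$. Using the same gluing and the identification $\partial Q'=\partial Q$, define
$$M_1=P_1,\qquad M_2=Q\cup_\partial Q'.$$

The map $\mathrm{id}\times e_0$ is simple, by the product formula. Removing $O\cong S^1\times D^3$ and its preimage does not change fundamental groups. The Mayer–Vietoris sequence of the universal covers and the sum formula then show that $Q'\to Q$ is a simple homotopy equivalence. Gluing it to the identity of $Q$ gives a simple homotopy equivalence
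$$e\colon M_2\to P_2. \tag{3}$$

For $r=1,2$, van Kampen's theorem gives $\pi_1M_r=\pi_1P_r=F_r\times C$. Here $F_1=\langle x\rangle$ and $F_2=\langle x,y\rangle$, where $x$ and $y$ are the $S^1$ factors of the first and second pieces. When $r$ is understood, we write
$$M=M_r,\qquad F=F_r,\qquad G=F\times C,\qquad Y=M\#D_k .$$
Then $\pi:=\pi_1Y=G*A_1*\dots*A_k$, with $A_l\cong\mathbb Z^4$. Let $p\colon\pi\to G$ be the retraction that kills the $A_l$. We use the classifying space $B\pi=BG\vee T$, where $T$ is the wedge of $k$ copies of $T^4$.

The groups $G$ and $A_l$ have nontrivial centres, so they are freely indecomposable. None is infinite cyclic. By the Kurosh theorem, every automorphism of $\pi$ takes $G$ onto a conjugate of itself and permutes the conjugacy classes of the $A_l$. In particular it preserves $\ker p$. So each homotopy self-equivalence $f$ of $Y$ determines a class
$$[f]\in\operatorname{Out}(G),$$
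and this assignment respects composition.

Put $S=\Lambda[F]$, a quotient of $\mathbb ZG$. The substitution $x\mapsto t$, $y\mapsto1$, followed by $\nu$, defines a homomorphism $K_1(S)\to NK_1(\Lambda)$. It kills $K_1(\Lambda)$ and the classes of elements of $G$. Through $p$ it induces a homomorphism $\operatorname{Wh}(\pi)\to\operatorname{Wh}(G)\to NK_1(\Lambda)$. We denote all these maps by $\nu$.

For $n\ge1$ define $\theta_n\colon\langle t\rangle\times C\to G$ by $\theta_n(g)=g$ and
$$\theta_n(t)=\begin{cases}x^n,&r=1,\\ y(xy)^n,&r=2.\end{cases}$$
Theorem C gives smooth h-cobordisms $(W_n;Y,Y_n)$ with torsions $\theta_{n*}\sigma$, all on the same manifold $Y$. Let $h_n\colon Y_n\to Y$ be their natural equivalences. By (1),
$$\tau(h_n)=\theta_{n*}(\bar\sigma-\sigma),\qquad \nu\tau(h_n)=\nu\phi_n(\bar\sigma-\sigma). \tag{4}$$
The $Y_n$ are closed, connected, orientable and pairwise smoothly h-cobordant. The families in Theorems A and B will be subfamilies of these.

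## 6. Torsions of self-equivalences

In this section $r$ is 1 or 2.

**Lemma 6.1.** Each $S$-module $H_j(M;S)$ is killed by 9 and has a finite free resolution. Every automorphism of it has torsion in the image of $K_1(\Lambda)$.

*Proof.* By (3) we may replace $M$ by $P_r$. The homology of the circle fibre with coefficients in $S$ is $S_0:=S/(g-1)=(\mathbb Z/9)[F]$ in degree 0, and it is zero in degree 1. So $H_*(M;S)=H_*(B_r;S_0)$ by the Serre spectral sequence. By Poincaré duality in $B_r$, the only nonzero modules are
$$H_0=\mathbb Z/9,\qquad H_2\cong H^1(F;S_0)=:J.$$

The standard resolution $0\to S_0^r\to S_0\to\mathbb Z/9\to0$ dualises to a resolution $0\to S_0\to S_0^r\to J\to0$, since $F$ is infinite. Endomorphisms of a module are the homotopy classes of self-maps of a free resolution. Dualising therefore identifies the endomorphisms of $J$ with those of $\mathbb Z/9$. So every automorphism of either module is multiplication by a unit of $\mathbb Z/9$.

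The module $S_0=S\otimes_\Lambda\mathbb Z/9$ has the free resolution induced from $\Lambda\xrightarrow{g-1}\Lambda$. The torsion of a scalar automorphism of $S_0$ thus comes from $K_1(\Lambda)$. Now apply Lemma 2.1 to the two resolutions above. ∎

**Proposition 6.2.** If $f\colon Y\to Y$ is a homotopy equivalence with $[f]=1$, then $\nu\tau(f)=0$.

*Proof.* After a homotopy, $f$ is based and $\alpha=\pi_1(f)$ satisfies $p\alpha=p$. So $f$ induces an $S$-linear self-equivalence of $C_*(Y;S)$. Its torsion represents the image of $\tau(f)$ in $K_1(S)/(\pm G)$. We compute it on homology.

The local system $S$ is constant on the summand $D_k$. In particular, the separating 3-sphere of $Y$ is null-homologous with coefficients in $S$. The pinch map $Y\to M\vee D_k$ therefore gives
$$H_j(Y;S)\cong H_j(M;S)\oplus\bigl(S\otimes_{\mathbb Z}H_j(D_k)\bigr),\qquad j=1,2,3.$$
Also $H_0(Y;S)=H_0(M;S)$ and $H_4(Y;S)=0$.

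The manifold $N_k$ is homotopy equivalent to $Z_k$, whose homology and cohomology agree with those of $T$ in degrees at most 2. The exact sequence of $(N_k,D_k)$ and Lefschetz duality give
$$H_1(D_k)\cong H_1(T),\qquad 0\to H^2(T)\to H_2(D_k)\to H_2(T)\to0,\qquad H^1(T)\cong H_3(D_k). \tag{5}$$
The maps are induced by the classifying map $D_k\to T$ and by Poincaré duality. In particular $H_*(D_k)$ is free abelian. So $H_j(M;S)$ is exactly the $\mathbb Z$-torsion submodule of $H_j(Y;S)$. It is preserved by $f$, and by Lemma 6.1 the torsion of $f$ on it is killed by $\nu$.

Write $\mathcal H_j$ and $\mathcal H^j$ for homology and cohomology with coefficients in $S$, modulo $\mathbb Z$-torsion. It remains to treat the free modules $\mathcal H_j(Y)$.

The central element $g$ acts trivially on the homology and cohomology of $G$ with coefficients in $S$. Since $1+g+\dots+g^8=0$ in $S$, these groups are killed by 9. From $B\pi=BG\vee T$ we obtain, for $j\ge1$,
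$$\mathcal H_j(\pi)=\bigoplus_lS\otimes H_j(A_l),\qquad \mathcal H^j(\pi)=\bigoplus_lS\otimes H^j(A_l).$$
The automorphism $\alpha$ carries each $A_l$ isomorphically onto a conjugate of some $A_{l'}$. Hence $\alpha_*$ and $\alpha^*$ permute these summands, and each nonzero block is an invertible integer matrix times an element of $G$. Their torsions are killed by $\nu$.

Let $c\colon Y\to M\vee D_k\to B\pi$ be the classifying map, and put $c^!(z)=c^*z\cap[Y]$. Tensoring (5) with $S$ gives isomorphisms
$$c_*\colon\mathcal H_1(Y)\to\mathcal H_1(\pi),\qquad c^!\colon\mathcal H^1(\pi)\to\mathcal H_3(Y),$$
and an exact sequence
$$0\to\mathcal H^2(\pi)\xrightarrow{c^!}\mathcal H_2(Y)\xrightarrow{c_*}\mathcal H_2(\pi)\to0 .$$
By naturality, $c_*f_*=\alpha_*c_*$ and $f_*c^!\alpha^*=(\deg f)\,c^!$. So $f$ acts on the displayed pieces as $\alpha_*$ or as $\pm(\alpha^*)^{-1}$. Lemma 2.1 now gives $\nu\tau(f)=0$. ∎

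**Corollary 6.3.** Let $n$ and $n'$ be prime to 3. Suppose that $s\colon Y_n\to Y_m$ and $s'\colon Y_{n'}\to Y_m$ are simple homotopy equivalences with
$$[h_m\,s\,h_n^{-1}]=[h_m\,s'\,h_{n'}^{-1}]\in\operatorname{Out}(G).$$
Then $n=n'$.

*Proof.* The self-equivalence $f=h_{n'}(s')^{-1}s\,h_n^{-1}$ of $Y$ has $[f]=1$. Since $(s')^{-1}s$ is simple, the composition formula gives
$$\tau(f)+f_*\tau(h_n)=\tau(h_{n'}).$$
The map $\nu$ factors through $\operatorname{Wh}(G)$, on which $f$ acts trivially. By Proposition 6.2, $\nu\tau(h_n)=\nu\tau(h_{n'})$. So $n=n'$ by (4) and Lemma 4.1. ∎

*Proof of Theorem A.* Take $r=1$. The group $\operatorname{Out}(\mathbb Z\times C)$ is finite. By Corollary 6.3, each $Y_m$ is simple homotopy equivalent to only finitely many $Y_n$ with $3\nmid n$. So the $Y_n$ represent infinitely many simple homotopy types. ∎

## 7. Inertial h-cobordisms and Theorem B

From now on $r=2$.

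**Proposition 7.1.** All the $Y_n$ are simple homotopy equivalent.

*Proof.* The elements $xy$ and $y$ form a basis of $F$. Let $\beta$ be the automorphism with $\beta(xy)=xy$ and $\beta(y)=y(xy)$. Every automorphism of $F$ is induced by an orientation-preserving diffeomorphism of $B_2=\partial\bigl(\natural_2\,S^1\times D^3\bigr)$, since Nielsen moves are realised by sliding, interchanging and flipping 1-handles. Choose such a diffeomorphism for $\beta$.

The Euler class of $P_2\to B_2$ is Poincaré dual to $\pm9[xy]$, so it is preserved. The diffeomorphism therefore lifts to an automorphism of the principal bundle $P_2$. On $\pi_1$ the lift fixes $g$ and sends $w\in F$ to $\beta(w)\gamma(w)$, for some homomorphism $\gamma\colon F\to C$. As $F$ is free, $\gamma$ lifts to $\mathbb Z$, so we can cancel it by a gauge transformation $B_2\to S^1$.

We obtain an orientation-preserving diffeomorphism of $P_2$ inducing $\beta\times\mathrm{id}_C$. Isotope it to fix a disc, and extend it by the identity to $P_2\#D_k$. Form the connected sums in the first piece $Q$, where the map $e$ of (3) is the identity. Then $e\#\mathrm{id}\colon Y\to P_2\#D_k$ is a simple equivalence. Conjugating by it gives a simple self-equivalence $\psi$ of $Y$ that induces $\beta\times\mathrm{id}_C$ on $G\subset\pi$, up to conjugation.

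We have $(\beta\times\mathrm{id}_C)\theta_n=\theta_{n+1}$. So (4) gives $\tau(\psi h_n)=\psi_*\tau(h_n)=\tau(h_{n+1})$. Hence $h_{n+1}^{-1}\psi h_n\colon Y_n\to Y_{n+1}$ is simple. ∎

Although $[\psi]$ has infinite order, inertial h-cobordisms are much more rigid. We prove this by comparing the $\rho$-invariants of $L$ and $L'$ across a hypersurface. The method goes back to Novikov's work on signatures of infinite cyclic covers; see also [Ne].

**Proposition 7.2.** Consider all topological h-cobordisms with both ends identified with $Y$. Their natural equivalences $f$ give only finitely many classes $[f]\in\operatorname{Out}(G)$.

*Proof.* Such h-cobordisms can be stacked and reversed, so the pairs $([f],\deg f)$ form a subgroup of $\operatorname{Out}(G)\times\{\pm1\}$. Let $\kappa\colon G\to C$ be the projection, and let $\alpha\in\operatorname{Aut}(G)$ represent $[f]$. Since $\operatorname{Hom}(G,C)$ is finite, the conditions
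$$\deg f=1,\qquad\kappa\alpha=\kappa$$
define a subgroup of finite index. We show that this subgroup is trivial.

Let $W$ be an h-cobordism satisfying these conditions. Then $\alpha$ preserves $F=\ker\kappa$ and fixes the torsion subgroup $C$ pointwise. By Nielsen's theorem, an automorphism of $F_2$ that is trivial on the abelianisation is inner. So it suffices to prove that $u\alpha=u$ for every homomorphism $u\colon G\to\mathbb Z$.

**Step 1: a cobordism between lens spaces.** Let $V\simeq M\vee Z_k$ be the cobordism from $M$ to $Y$ used in §3. Glue a copy of $V$ to each end of $W$ to get
$$\widehat W=V_0\cup_YW\cup_YV_1 .$$
Since $\deg f=1$, this is an oriented cobordism from $M$ to $M$. Identify $\pi_1\widehat W$ with $\pi$ using $V_0$. The fundamental group of either boundary component maps onto a conjugate of $G$. So there is a classifying map of pairs
$$c\colon(\widehat W,\partial\widehat W)\to(B\pi,BG).$$
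The homomorphism $\kappa p$ restricts to $\kappa$ at both ends. The homomorphism $up$ restricts to $u$ at one end and to $u\alpha$ at the other.

The pieces $Q$ and $Q'$ of $M$ contain slices $\{\mathrm{pt}\}\times L$ and $\{\mathrm{pt}\}\times L'$. The class $u$ is dual to the union $\Sigma(u)$ of $u(x)$ parallel copies of $L$ and $u(y)$ parallel copies of $L'$, where signs indicate orientations.

Represent $up$ by a map $\widehat W\to S^1$ that has $\Sigma(u)$ and $\Sigma(u\alpha)$ as the transverse preimages of a point at the two ends. By topological transversality [FQ, Chapter 9], we may assume that the whole preimage is a compact oriented bicollared 4-manifold $X$. Orient it so that
$$\partial X=\Sigma(u\alpha)\sqcup-\Sigma(u).$$

For a character $\chi$ of $C$, let $\mathbb C_\chi$ be the local system given by $\chi\kappa p$. Let $\operatorname{sign}_\chi X$ be the signature of the hermitian intersection form on $H_2(X;\mathbb C_\chi)$. In Steps 2 and 3 we prove
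$$\operatorname{sign}_\chi X=0\qquad\text{for }\chi\ne1. \tag{6}$$

**Step 2: the infinite cyclic cover.** Fix $\chi\neq1$. Let a subscript $\infty$ denote the $\mathbb Z$-cover defined by $up$. Homology of such a cover with coefficients in $\mathbb C_\chi$ is homology of the base with coefficients in the local system $\mathcal L=\mathbb C_\chi[t^{\pm1}]$.

On each $V_i\simeq M\vee Z_k$, the system $\mathcal L$ is constant over $Z_k$, and $g$ acts by the scalar $\chi(g)\ne1$. So $M$ is $\mathcal L$-acyclic, by (3) and the Serre spectral sequence. The space $BG$ is also $\mathcal L$-acyclic, because $g$ is central. Since $H_2(Z_k)=H_2(T)$, the maps
$$H_2(V_i;\mathcal L)\to H_2(\pi;\mathcal L)$$
are isomorphisms.

The inclusions $Y\to V_i$ are isomorphisms on $\pi_1$, hence on $H_1(-;\mathcal L)$. The map $H_2(Y;\mathcal L)\to H_2(\pi;\mathcal L)$ is onto. The Mayer–Vietoris sequence therefore identifies $H_2(\widehat W;\mathcal L)$ with the quotient of $H_2(\pi;\mathcal L)^2$ by the antidiagonal. It follows that
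$$c_*\colon H_2(\widehat W_\infty;\mathbb C_\chi)\xrightarrow{\ \cong\ }H_2(B\pi_\infty,BG_\infty;\mathbb C_\chi)=\bigoplus_\lambda H_2(T_\lambda;\mathbb C), \tag{7}$$
where the $T_\lambda$ are the lifts of the 4-tori of $T$.

**Step 3: proof of (6).** The boundary of $X$ is $\mathbb C_\chi$-acyclic. So the form on
$$\mathcal I=H_2(X;\mathbb C_\chi)=H_2(X,\partial X;\mathbb C_\chi)$$
is nondegenerate.

A lift of $X$ cuts $\widehat W_\infty$ into two parts $W^+$ and $W^-$. Let $K^\pm$ be the kernel of $\mathcal I\to H_2(W^\pm;\mathbb C_\chi)$. Each $K^\pm$ is isotropic, because $X$ lies in the boundary of $W^\pm$. By the Mayer–Vietoris sequence,
$$K:=K^++K^-=\ker\bigl(\mathcal I\to H_2(\widehat W_\infty;\mathbb C_\chi)\bigr).$$

Pulling back a hermitian form along a surjection does not change its signature. The pullback of the form on $K$ to $K^+\oplus K^-$ is isomorphic to its negative, via $(v,w)\mapsto(v,-w)$. So $\operatorname{sign}K=0$. For any subspace $K$ of a nondegenerate hermitian space $\mathcal I$ we have $\operatorname{sign}\mathcal I=\operatorname{sign}K+\operatorname{sign}K^\perp$. It remains to treat $K^\perp$.

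Poincaré duality identifies $K^\perp$ with the annihilator of $K$ in $H^2(X,\partial X;\mathbb C_{\bar\chi})$. By (7), this annihilator is the image of
$$c^*\colon\prod_\lambda H^2(T_\lambda;\mathbb C)=H^2(B\pi_\infty,BG_\infty;\mathbb C_{\bar\chi})\to H^2(X,\partial X;\mathbb C_{\bar\chi}).$$
Write $c_*[X,\partial X]=\sum n_\lambda[T_\lambda]$, a finite sum in $H_4(B\pi_\infty,BG_\infty;\mathbb Z)$. The cup product form of $X$ pulls back to
$$(v,w)\longmapsto\sum_\lambda n_\lambda\langle v_\lambda\cup\overline{w_\lambda},[T_\lambda]\rangle .$$
This form has signature zero, because $T^4$ has signature zero. So $\operatorname{sign}K^\perp=0$, which proves (6).

**Step 4: the $\rho$-invariants.** Let $\widetilde X$ be the $C$-cover of $X$ defined by $\kappa p$. Its boundary consists of copies of $S^3$ with the two linear actions of §5. Put
$$a=u\alpha(x)-u(x),\qquad b=u\alpha(y)-u(y).$$
The $G$-signature theorem [AS, §7] computes the equivariant signature of $\widetilde X$ from its boundary. It applies to free actions on topological manifolds by [Wa, §14B]. It gives
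$$\operatorname{sign}(g^j,\widetilde X)=\pm\Bigl(a\cot^2\frac{\pi j}9+b\cot\frac{2\pi j}9\cot\frac{5\pi j}9\Bigr),\qquad 1\le j\le8,$$
with a sign independent of $j$. By (6), only the trivial character contributes to the left side. So the left side equals $\operatorname{sign}X$ for every $j$.

For $j=1,2,3,4$, the function $\cot^2(\pi j/9)$ is strictly decreasing. The function $\cot(2\pi j/9)\cot(5\pi j/9)$ has signs $-,+,+,-$, so it is not an affine function of the first. Hence $b=0$, and then $a=0$. Thus $u\alpha=u$, as required. ∎

*Proof of Theorem B.* The $Y_n$ are smoothly h-cobordant by construction, and simple homotopy equivalent by Proposition 7.1.

Fix $m$. Suppose that $3\nmid n$ and that $W'$ is a topological s-cobordism from $Y_m$ to $Y_n$. Its natural equivalence $s\colon Y_n\to Y_m$ is simple. The union $W_m\cup W'\cup W_n$ is an h-cobordism from $Y$ to $Y$ with natural equivalence $h_m\,s\,h_n^{-1}$. By Proposition 7.2, there are only finitely many possibilities for $[h_m\,s\,h_n^{-1}]$. By Corollary 6.3, each possibility occurs for at most one $n$.

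So each topological s-cobordism class contains only finitely many $Y_n$ with $3\nmid n$. Choosing one from each class that occurs gives the required infinite family. ∎
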